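\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathscr E}
\allowdisplaybreaks

\begin{document}
\title[Finite-entropy solutions of the one-species VMB system]{Finite-entropy solutions and the diffusive limit of the one-species Vlasov--Maxwell--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Navier--Stokes--Fourier--Maxwell system from the one-species Vlasov--Maxwell--Boltzmann system on the three-dimensional torus, globally in time, assuming only that the scaled initial entropy is bounded. The data may be large, rough and ill-prepared. The kernels include hard spheres and all inverse power laws softer than hard spheres and harder than Coulomb, with or without angular cutoff. Without cutoff, renormalized solutions with defect measure exist, and every family of them converges along subsequences to a weak solution in Leray's energy class. With cutoff, where the existence of renormalized solutions is open, the same conclusion holds for all weak limits of a DiPerna--Lions approximation. The proof also covers the quasi-static scaling of Ars\'enio and Saint-Raymond, whose theorem was conditional and concerned a constant kernel. The main tools are collision estimates that are uniform in the angular cutoff and a uniform gain of integrability for the fluctuations.
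\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Problem}

Electrons moving through a uniform background of immobile ions are described by the one-species Vlasov--Maxwell--Boltzmann (VMB) system. We study it for $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$, in the diffusive scaling
\begin{equation}\label{VMB}
\left\{\begin{aligned}
&\partial_tF+\frac1\eps v\cdot\nabla_xF+(\alpha E+v\times B)\cdot\nabla_vF=\frac1{\eps^2}Q(F),\\
&\tau\partial_tE-\nabla_x\times B=-\frac1\eps\int vF\,dv,\qquad \tau\partial_tB+\nabla_x\times E=0,\\
&\nabla_x\cdot E=\frac1\tau\Big(\int F\,dv-1\Big),\qquad \nabla_x\cdot B=0.
\end{aligned}\right.
\end{equation}
Here $\eps\in(0,1]$ is the Knudsen number, $\alpha=\eps/\tau$, and either $\tau=1$ or $\tau=\eps$. The first choice is the scaling of \cite{WZGX,LXZ}. The second is the more singular quasi-static scaling of \cite{ASR,CYZ}. The collision operator is
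\[
Q(F)=\iint_{\R^3\times\mathbb S^2}K(z,\sigma)(F'F_*'-FF_*)\,dv_*d\sigma,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|z|}2\sigma,\qquad z=v-v_*.
\]
The kernel is $K=|z|^\gamma b(\cos\vartheta)$, where $\cos\vartheta=\sigma\cdot z/|z|$. As usual we symmetrize it so that $b=0$ for $\vartheta>\pi/2$. We assume that, for some $c_b>0$,
\begin{equation}\label{A}
-3<\gamma\le1,\qquad 0<s<1,\qquad \gamma+2s<2,\qquad c_b\le b(\cos\vartheta)\le c_b^{-1}\vartheta^{-2-2s}\quad(0<\vartheta\le\pi/2).
\end{equation}
The singularity of $b$ is allowed but not required. Thus \eqref{A} covers hard spheres, the potentials $|x|^{1-\ell}$ with $2<\ell<\infty$, and their truncations $\min(b,C)$.

For small smooth perturbations of a Maxwellian, the global theory of the VMB system began with Guo \cite{Guo}. The one-species system with cutoff was treated by Duan \cite{Duan} and Lei--Zhao \cite{LZ}, and its diffusive limits by Wu--Zhou--Gong--Xu \cite{WZGX} and Chen--Yang--Zhong \cite{CYZ}. Recently Liu--Xu--Zhou \cite{LXZ} obtained uniform global solutions and the incompressible Navier--Stokes--Fourier--Maxwell (NSFM) limit in $\R^3$ without cutoff. They assume $\max\{-3,-\frac32-2s\}<\gamma<-2s$ and data that are small in a Sobolev norm of order at least seven with Gaussian weights and in a negative Sobolev norm. For the limit they also require well-prepared data. Their paper is the starting point of ours. We ask whether the limit holds under the physical bounds alone.

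For a neutral gas, this is the program of Bardos--Golse--Levermore \cite{BGL}, which passes from the renormalized solutions of DiPerna--Lions \cite{DL} to Leray solutions. After the work of Lions--Masmoudi \cite{LM}, it was completed by Golse--Saint-Raymond \cite{GS1,GS2}. It was extended to soft potentials by Levermore--Masmoudi \cite{LevM}, and to the non-cutoff solutions of Alexandre--Villani \cite{AV} by Ars\'enio \cite{Ar}.

For plasmas, the closest result is due to Ars\'enio--Saint-Raymond \cite{ASR}. They derive the quasi-static limit in $\R^3$ for the constant kernel, \emph{assuming} that renormalized solutions exist. For cutoff kernels this existence problem is open, and only generalized solutions obtained as limits of approximations are available \cite{Li94}. Without cutoff, solutions with a defect measure were announced in the note \cite{ASR13}. The preface of \cite{ASR} defers unconditional limit theorems in both cases to a second volume which, to our knowledge, has not appeared. We prove such theorems here, for one species on the torus and for all kernels satisfying \eqref{A}.

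\subsection{Reformulation}

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and write $F=\mu G$. With $\mathfrak h(y)=y\log y-y+1$, set
\[
\mathcal H^\eps(t)=\frac1{\eps^2}\iint\mu\,\mathfrak h(G)\,dvdx+\frac12\|(E,B)\|_{L^2}^2,\qquad
q=\sqrt{F'F_*'}-\sqrt{FF_*},\qquad D(F)=\iiint Kq^2\,dvdv_*d\sigma.
\]
The usual entropy production is at least $D(F)$. Data $(F_0,E_0,B_0)$ are \emph{admissible} if $F_0\ge0$, $\mathcal H^\eps(0)<\infty$, and the two divergence constraints in \eqref{VMB} hold. For $n\in\mathbb N$, let $Q_n$ and $D_n$ be defined with the bounded kernel
\[
K_n=\min(|z|^\gamma,n)\min(b,n).
\]
The index $n=\infty$ refers to $K$ itself. Let $\mathscr R$ be the space of smooth functions on $[0,\infty)$ that are constant near infinity. Derivatives of such functions are denoted by a dot. For $\beta\in\mathscr R$ we define the distribution $\dot\beta(G)Q(F)$ by
\begin{equation}\label{defQ}
\int\varphi\,\dot\beta(G)Q(F)\,dv=\lim_{n\to\infty}\int\varphi\,\dot\beta(G)Q_n(F)\,dv,\qquad\varphi\in C_c^\infty(\R^3).
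\end{equation}
Lemma \ref{upper} shows that this limit exists and is bounded by $C(1+D(F)+\int\jv^2F\,dv)$.

\begin{definition}\label{ren}
A triple $(F,E,B)$ with $F\ge0$ is a \emph{renormalized solution} of \eqref{VMB} with admissible data if the following hold.

(i) Maxwell's equations in \eqref{VMB} hold weakly, with data $(E_0,B_0)$.

(ii) For almost every $t>0$,
\begin{gather}
\iint|v|^2F(t)+\eps^2\|(E,B)(t)\|_{L^2}^2\le\iint|v|^2F_0+\eps^2\|(E_0,B_0)\|_{L^2}^2,\label{energy}\\
\mathcal H^\eps(t)+\frac1{\eps^4}\int_0^t\!\!\int D(F)\,dxdt'\le\mathcal H^\eps(0).\label{entropy}
\end{gather}

(iii) For each concave $\beta\in\mathscr R$ there is a Radon measure $m_\beta\ge0$ on $[0,\infty)\times\T^3\times\R^3$ such that
\begin{equation}\label{req}
\Big(\partial_t+\frac v\eps\cdot\nabla_x\Big)(\mu\beta(G))+\nabla_v\cdot\big(\mathsf F\mu\beta(G)\big)
=\alpha E\cdot v\mu\big(G\dot\beta(G)-\beta(G)\big)+\frac1{\eps^2}\dot\beta(G)Q(F)+m_\beta
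\end{equation}
holds weakly with datum $\mu\beta(G_0)$. Here $\mathsf F=\alpha E+v\times B$.
\end{definition}

This is the notion of \cite{AV}, written for $G$. Every $\beta\in\mathscr R$ is a difference of concave elements of $\mathscr R$. So \eqref{req} holds for all $\beta\in\mathscr R$, with a signed measure that is linear in $\beta$ and vanishes for constant $\beta$. Gauss's law gives $\iint F\,dvdx=1$.

We also use an approximation in the manner of \cite{DL,DLVM}. Let $\Pi_n$ be the projection onto the Fourier modes of length at most $n$. The \emph{$n$-th regularized system} is obtained from \eqref{VMB} by applying $\Pi_n$ to $(E_0,B_0)$ and to the sources in Maxwell's equations, and by replacing $Q$ with
\[
\lambda Q_n,\qquad \lambda=\Big(1+\frac1n\int F\,dv\Big)^{-1}.
\]
Its fields lie in the range of $\Pi_n$. By a solution of this system we mean a triple satisfying (i)--(iii) with these changes, with $\lambda D_n$ in place of $D$, and with $m_\beta=0$.

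\begin{definition}
A \emph{limit solution} of \eqref{VMB} is a limit of such solutions along a sequence $n\to\infty$, weakly in $L^1((0,T)\times\T^3\times\R^3)$ for $F$ and weakly-$*$ in $L^\infty(0,T;L^2)$ for $(E,B)$, for all $T$.
\end{definition}

\subsection{Notations}

We write $\jv=(1+|v|^2)^{1/2}$, $f=\sqrt F$, $h=\sqrt G$, $|F|_1=\int F\,dv$, and
\[
\langle\phi,\psi\rangle=\int\phi\psi\mu\,dv,\qquad\jump\phi=\phi'+\phi_*'-\phi-\phi_*.
\]
An \emph{invariant} is a linear combination $P$ of $1,v_1,v_2,v_3,|v|^2$, and $|P|$ is the norm of its coefficients. The ball of radius $L$ in $\R^3_v$ is $\mathbb B_L$. We fix a smooth radial $\chi$ with $\one_{\mathbb B_1}\le\chi\le\one_{\mathbb B_2}$ and set $\chi_R=\chi(\cdot/R)$. We also fix a concave $\beta_1\in\mathscr R$ that equals $y-1$ on $[0,\frac32]$ and is constant on $[2,\infty)$. The Leray projection is $\mathcal P$. Implicit constants never depend on $\eps$, $n$ or $R$, except in Section \ref{S4}, where $\eps$ is fixed.

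\subsection{Main Results}

Let $\nu,\kappa>0$ be the viscosity and heat conductivity defined in \eqref{coeff}, and put $\Theta=\frac35\theta-\frac25\rho$. For $\tau=1$ the limit is the NSFM system
\begin{equation}\label{NSFM}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla_xu-\nu\Delta_xu+\nabla_xp=E+u\times B,&&\nabla_x\cdot u=0,\\
&\partial_t\Theta+u\cdot\nabla_x\Theta-\kappa\Delta_x\theta=0,&&\nabla_x(\rho+\theta)=0,\\
&\partial_tE-\nabla_x\times B=-u,\quad\partial_tB+\nabla_x\times E=0,&&\nabla_x\cdot E=\nabla_x\cdot B=0.
\end{aligned}\right.
\end{equation}
Since $\rho$ has mean zero, $\Theta-\theta$ is a constant here. For $\tau=\eps$ the limit is the quasi-static system of \cite{ASR}, which we write as
\begin{equation}\label{QS}
\left\{\begin{aligned}
&\partial_t(\nabla_x\times u+B)+\nabla_x\times(u\cdot\nabla_xu-\nu\Delta_xu-\rho E-u\times B)=0,\\
&\partial_t\Theta+u\cdot\nabla_x\Theta-\kappa\Delta_x\theta=0,\\
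&\nabla_x\times B=u,\quad\nabla_x\cdot B=0,\quad E=\nabla_x(\rho+\theta),\quad\nabla_x\cdot E=\rho.
\end{aligned}\right.
\end{equation}

Our first result supplies the solutions. Its second assertion goes back to \cite{ASR13}; we prove it in the form needed here.

\begin{theorem}\label{th1}
Assume \eqref{A}. For every $\eps\in(0,1]$ and all admissible data, \eqref{VMB} has a global limit solution. If $\int_{\mathbb S^2}b\,d\sigma=\infty$, every limit solution is a renormalized solution.
\end{theorem}

The main result is the following.

\begin{theorem}\label{th2}
Assume \eqref{A}, and let $\tau=1$ or $\tau=\eps$. Let $(F_0^\eps,E_0^\eps,B_0^\eps)$ be admissible data with
\[
\mathcal H_0:=\limsup_{\eps\to0}\mathcal H^\eps(0)<\infty.
\]
For each $\eps$, let $(F^\eps,E^\eps,B^\eps)$ be any renormalized solution or any limit solution of \eqref{VMB}. Then every sequence $\eps\to0$ has a subsequence along which, for all $T>0$,
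\begin{align*}
\frac{F^\eps-\mu}\eps&\rightharpoonup\Big(\rho+u\cdot v+\theta\frac{|v|^2-3}2\Big)\mu&&\text{weakly in }L^1((0,T)\times\T^3\times\R^3;\jv^2dtdxdv),\\
(E^\eps,B^\eps)&\rightharpoonup(E,B)&&\text{weakly-$*$ in }L^\infty(0,T;L^2),
\end{align*}
and $\eps^{-1}\int(1,v,\frac{|v|^2}3-1)(F_0^\eps-\mu)\,dv$ and $(E_0^\eps,B_0^\eps)$ converge weakly to $(\rho_0,u_0,\theta_0)\in L^2$ and $(E_0,B_0)\in L^2$. For almost every $t$,
\begin{equation}\label{Leray}
\frac12\int\Big(\rho^2+|u|^2+\frac32\theta^2+|E|^2+|B|^2\Big)(t)\,dx+\int_0^t\!\!\int\Big(\nu|\nabla_xu|^2+\frac52\kappa|\nabla_x\theta|^2\Big)dxdt'\le\mathcal H_0.
\end{equation}
Moreover, the limit is a global weak solution, with $\Theta(0)=\frac35\theta_0-\frac25\rho_0$, of the following system:
\begin{itemize}
\item if $\tau=1$, of \eqref{NSFM} with $(u,E,B)(0)=(\mathcal Pu_0,E_0,B_0)$;
\item if $\tau=\eps$, of \eqref{QS} with $(\nabla_x\times u+B)(0)=\nabla_x\times u_0+B_0$.
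\end{itemize}
\end{theorem}

\begin{remark}
Let $\tau=1$ and let $u_0,\theta_0,E_0,B_0\in L^2$ be arbitrary, with $u_0,E_0,B_0$ divergence free and $\int\theta_0=0$. Approximate $(u_0,\theta_0)$ in $L^2$ by $(u_0^\eps,\theta_0^\eps)$, bounded by $\frac12\eps^{-1/2}$ and with $\int\theta_0^\eps=0$. Let $F_0^\eps$ be the Maxwellian with density $1-\eps\theta_0^\eps$, velocity $\eps u_0^\eps$ and temperature $1+\eps\theta_0^\eps$. Put $E_0^\eps=E_0-\eps\nabla_x\Delta_x^{-1}\theta_0^\eps$ and $B_0^\eps=B_0$. Then $\mathcal H_0$ is the initial fluid energy, so \eqref{Leray} is Leray's inequality. Thus all such finite-energy fluid data are reached.
\end{remark}

\begin{remark}
Theorem \ref{th2} concerns weak solutions on the torus. It does not contain the uniqueness and decay statements of \cite{LXZ}, and we do not treat $\R^3$ or two species. For cutoff kernels we do not claim that limit solutions are renormalized. The theorem shows that their hydrodynamic limit is correct either way.
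\end{remark}

\subsection{Difficulties and Strategies}

For soft potentials, the perturbative theory controls the force through velocity weights and time decay of $E$. Neither is available here. We instead truncate $G$ at a fixed height, which makes all velocity moments finite, at the price of errors in the conservation laws. This framework, the use of $\sqrt G$, and the role of nonlinear compactness come from \cite{BGL,GS1,GS2}. Three techniques then allow us to treat all kernels together.

\smallskip\noindent\textbf{1. Defect estimates uniform in the cutoff.}
Let $X$ be a weighted mass of the set where $G>3/2$ or $|v|>R$. Lemma \ref{upper} bounds the conservation defects by $R^2D+\sqrt{DX}$, uniformly in the angular truncation. It rests on a weighted form of the cancellation lemma of \cite{ADVW}. As in \cite{Ar}, the defect measure is controlled through the global conservation laws. The main task is then to prove $\iint X\,dxdt=o(\eps^2)$.

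\smallskip\noindent\textbf{2. Distance to local Maxwellians.}
When $f$ is close to $\sqrt\mu$ in $L^2$, we find a Maxwellian $M$ with $\int\jv^{-3}(f-\sqrt M)^2\lesssim D$. No further moments are needed. The proof averages the hard-sphere spectral gap over the temperature. This estimate also identifies the viscous fluxes, without pointwise information on the Burnett functions.

\smallskip\noindent\textbf{3. Gain of integrability.}
Following \cite{Li98,ASR11,ASR}, we obtain velocity regularity from the gain term and transfer it to $x$. We make this transfer quantitative. The truncated quadratic fluctuation, which the entropy bounds only in $L^1_x$, is then bounded in $L^{51/50}_{t,x}$. Hence the set where $f$ is far from $\sqrt\mu$ has measure $o(\eps^2)$.

\smallskip
Acoustic and electromagnetic waves are handled by compensated compactness, as in \cite{LM99,ASR}. Section \ref{S2} contains the collision estimates and Section \ref{S3} the uniform bounds. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{S4} and \ref{S5}. Appendix \ref{App} gives the averaging lemma.

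\section{New Estimates for the Collision Operator}\label{S2}

In this section $F=F(v)\ge0$ has a finite second moment, $1\le n\le\infty$, and $D=D_n(F)<\infty$. Put $\varkappa=\max(\gamma+2s,0)<2$ and $\Psi(z)=|z|^\gamma\langle z\rangle^{2s}$. By \eqref{A}, for every $a>0$,
\begin{equation}\label{ang}
\int K\min(\vartheta^2\langle z\rangle^2,1)\,d\sigma\lesssim\Psi(z),\qquad\int\mu^a(v)\Psi(v-v_*)\,dv\le C_a\langle v_*\rangle^\varkappa.
\end{equation}
The measure $K_n\,dvdv_*d\sigma$ is invariant under the exchange of primed and unprimed variables, and of starred and unstarred ones. We use these symmetries together with the identity
\begin{equation}\label{qq}
F'F_*'-FF_*=q^2+2q\sqrt{FF_*}.
\end{equation}
For $R\ge1$, let $\mathbf e$ be the indicator function of $\{G>3/2\}\cup\{|v|>R\}$, and define
\[
X=\int\big(\jv^\varkappa F+\mu^{4/5}\big)\mathbf e\,dv,\qquad Y=\int\jv^2(f-\sqrt\mu)^2\,dv.
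\]

\subsection{Upper Bounds}

\begin{lemma}\label{cancel}
Let $U_1,U_2\in C^2_b(\R^3)$ with $U_1(0)=U_2(0)$, and let $n<\infty$. Then
\[
\iint K_n\big[U_1(v'-v)F_*'-U_2(v'-v)F_*\big]dv_*d\sigma=\int S_n(z)F(v-z)\,dz,
\]
where $|S_n|\lesssim(\|U_1\|_{C^2}+\|U_2\|_{C^2})\Psi$ and $S_n(z)$ converges as $n\to\infty$ for $z\neq0$.
\end{lemma}

\begin{proof}
Write $\sigma=\cos\vartheta\,z/|z|+\sin\vartheta\,\xi$ with $\xi\perp z$, and put $c=\cos(\vartheta/2)$. The vector $\tilde z=v-v_*'$ has length $c|z|$, and $v'-v=|\tilde z|\tan(\vartheta/2)\tilde\xi$ with a unit vector $\tilde\xi\perp\tilde z$. For fixed $\vartheta$, the map $(z,\xi)\mapsto(\tilde z,\tilde\xi)$ dilates $z$ and rotates the frame, so $dzd\xi=c^{-3}d\tilde zd\tilde\xi$. With $\phi_n(r)=\min(r^\gamma,n)$, it follows that $S_n(z)$ is the integral against $\min(b,n)\sin\vartheta\,d\vartheta d\xi$ of
\[
c^{-3}\phi_n(|z|/c)\,U_1\big(|z|\tan\tfrac\vartheta2\,\xi\big)-\phi_n(|z|)\,U_2\big(\tfrac12|z|\sin\vartheta\,\xi-\sin^2\tfrac\vartheta2\,z\big).
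\]
We have $c^{-3}\phi_n(|z|/c)=\phi_n(|z|)(1+O(\vartheta^2))$, and the terms linear in $\xi$ have zero average. By Taylor's formula, the average in $\xi$ is therefore at most $C(\|U_1\|_{C^2}+\|U_2\|_{C^2})|z|^\gamma\min(\vartheta^2\langle z\rangle^2,1)$. Now apply \eqref{ang} and dominated convergence.
\end{proof}

For a bounded interval $I\subset[0,\infty)$ and a weight $w\ge0$, set
\begin{gather*}
\Lambda(y)=\int_0^y\one_I,\qquad W=\chi(v'-v)\big(w(v)+w(v')\big),\\
\mathcal I=\iiint K_nW\mu F_*\big(\Lambda(G')-\Lambda(G)\big)^2.
\end{gather*}

\begin{lemma}\label{fisher}
\emph{(1)} If $I=[0,L]$ and $w=\chi_L$ with $L\ge2$, then $\mathcal I\le C_L(D+Y)$.

\emph{(2)} If $I=[\frac32,2]$ and $w=\jv^4\chi_{2R}$, then $\mathcal I\lesssim R^4D+X$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume $n<\infty$, so that $\mathcal I<\infty$. Let $\Omega(y)=\int_1^yt\one_I(t)\,dt$. Integrate the identity
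\[
G'G_*'-GG_*=G_*(t-G)+G_*'(G'-t)+t(G_*'-G_*)
\]
against $\one_I(t)\,dt$ from $G$ to $G'$. The integrals of $t-G$ and $G'-t$ are each at least $\frac12(\Lambda(G')-\Lambda(G))^2$. Multiplying by $K_nW\mu\mu_*$, integrating, and using the symmetries, we get
\begin{equation}\label{fi}
\mathcal I\le\iiint K_nW\big(\Lambda(G')-\Lambda(G)\big)(F'F_*'-FF_*)+2\int\Omega(G)\mathcal S\,dv,
\end{equation}
where $\mathcal S(v)=\iint K_nW(\mu'F_*'-\mu F_*)\,dv_*d\sigma$.

The first integrand is symmetric and vanishes unless $\min(G,G')\le\sup I$. At the cost of a factor $2$ we may therefore restrict it to $G\le\sup I$. By \eqref{qq}, this term is at most $C\|w\|_\infty D+C(\|w\|_\infty D\,\mathcal I)^{1/2}$.

Next, $\mathcal S$ is linear in $F$ and vanishes for $F=\mu$. Apply Lemma \ref{cancel} with $U_1(y)=W(v,v+y)\mu(v+y)$ and $U_2(y)=W(v,v+y)\mu(v)$. These functions are supported in $|y|\le2$, so
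\[
|\mathcal S(v)|\lesssim\mu^{9/10}(v)\int\Psi(v-v_*)|F_*-\mu_*|\,dv_*.
\]
In case (1), $\mathcal S$ is supported in $\mathbb B_{2L+2}$, and $|\Omega(G)|\lesssim d:=\min(|h-1|,1)$. Since
\[
d\,|F_*-\mu_*|\le d^2\mu_*+2(f_*-\sqrt{\mu_*})^2,
\]
\eqref{ang} bounds the last term of \eqref{fi} by $C_LY$. In case (2), $|\Omega(G)|\lesssim\mathbf e$ and $|F_*-\mu_*|\le\mu_*+F_*\mathbf e_*$, so that term is at most $CX$.
\end{proof}

\begin{lemma}\label{upper}
\emph{(1)} Let $\omega$ be Lipschitz on $[0,\infty)$ and vanish on $[L,\infty)$, and let $\varphi$ be Lipschitz and supported in $\mathbb B_L$, where $L\ge2$. Then $\int\varphi\omega(G)Q_n(F)\,dv=\mathcal T_1+\mathcal T_2$, where
\begin{equation}\label{T12}
\begin{aligned}
\mathcal T_1&=\iiint K_n\,\omega(G)\,\tilde\varphi\,(F'F_*'-FF_*),\qquad
\tilde\varphi=\varphi\one_{|v'-v|>1}+\tfrac12(\varphi-\varphi')\one_{|v'-v|\le1},\\
\mathcal T_2&=-\frac14\iiint_{|v'-v|\le1}K_n(\varphi+\varphi')\big(\omega(G')-\omega(G)\big)(F'F_*'-FF_*).
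\end{aligned}
\end{equation}
Both integrals converge absolutely, also for $n=\infty$, and
\[
|\mathcal T_1|\le C_{L,\omega}\|\varphi\|_{W^{1,\infty}}\Big(D+\sqrt{D(Y+\omega(1)^2)}\Big),\qquad
|\mathcal T_2|\le C_{L,\omega}\|\varphi\|_{L^\infty}\big(D+\sqrt{DY}\big).
\]
\emph{(2)} For every invariant $p$,
\[
\Big|\int p\chi_R\dot\beta_1(G)Q_n(F)\,dv\Big|\lesssim|p|\big(R^2D+\sqrt{DX}\big).
\]
\end{lemma}

\begin{proof}
For $n<\infty$, formula \eqref{T12} follows by symmetrizing the part $|v'-v|\le1$. We estimate the integrals of the absolute values, uniformly in $n$. Monotone and dominated convergence then give the case $n=\infty$ and justify \eqref{defQ}.

(1) By symmetry we may restrict $\mathcal T_2$ to $G\le L$. As $|\omega(G')-\omega(G)|\lesssim|\Lambda(G')-\Lambda(G)|$, \eqref{qq} gives $|\mathcal T_2|\lesssim\|\varphi\|_\infty(D+\sqrt{D\mathcal I})$, and Lemma \ref{fisher}(1) applies. Similarly,
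\begin{equation}\label{NN}
|\mathcal T_1|\lesssim\|\varphi\|_\infty D+\sqrt{DN},\qquad N=\iiint K_n\,\omega(G)^2\tilde\varphi^2FF_*.
\end{equation}
We have
\[
\tilde\varphi^2\lesssim\|\varphi\|^2_{W^{1,\infty}}\one_{\mathbb B_{L+1}}(v)\min(|v'-v|^2,1),\qquad F_*\le2\mu_*+2(f_*-\sqrt{\mu_*})^2.
\]
Also $|\omega(G)-\omega(1)|\lesssim\min(|h-1|,1)$. Thus \eqref{ang} yields $N\lesssim\|\varphi\|_{W^{1,\infty}}^2(Y+\omega(1)^2)$.

(2) Take $|p|=1$, $\varphi=p\chi_R$ and $\omega=\dot\beta_1$. Let $\Sigma=\{\mathbf e+\mathbf e_*+\mathbf e'+\mathbf e_*'\ge1\}$. This set is invariant under the symmetries, and $\jump{\varphi\omega(G)}=\jump p=0$ outside it. So the collisions outside $\Sigma$ contribute nothing, and \eqref{T12} holds with both integrals restricted to $\Sigma$.

Lemma \ref{fisher}(2) gives $|\mathcal T_2|\lesssim R^2D+\sqrt{DX}$. In \eqref{NN} we now have
\[
\tilde\varphi^2\lesssim\jv^4\min(|v'-v|^2,1),\qquad\omega(G)^2FF_*\lesssim\mu F_*\mathbf e_*+\mu\mu_*.
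\]
The term $\mu F_*\mathbf e_*$ contributes at most $CX$ to $N$. For the other term we use $\jv^4\mu\mu_*\lesssim(\mu\mu_*)^{9/10}$. By the symmetries, its integral over $\Sigma$ is at most $C\iint\Psi\,(\mu\mu_*)^{9/10}\mathbf e\lesssim X$.
\end{proof}

\subsection{Lower Bounds}

We use two classical facts. The first is the spectral gap for hard spheres \cite[Chapter 7]{CIP}: for $k\in L^2(\jv\mu\,dv)$ there is an invariant $p$ such that
\begin{equation}\label{gap}
\int\jv\mu(k-p)^2\lesssim\iiint|z|\mu\mu_*\jump k^2.
\end{equation}
By an affine change of variables, \eqref{gap} holds uniformly for Maxwellians with parameters in a compact set. The second is the smoothing property of the gain term \cite{Li94,BD}: if $\tilde b$ is bounded, then
\begin{equation}\label{BD}
\Big\|\iint\tilde b(\cos\vartheta)\,\phi'\phi_*'\,dv_*d\sigma\Big\|_{\dot H^1(\R^3)}\le C_{\tilde b}\|\jv^2\phi\|_{L^2}^2.
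\end{equation}

Put $\mathcal E=|v|^2+|v_*|^2$. By \eqref{A},
\begin{equation}\label{low}
K_n(z,\sigma)+K_n(z,-\sigma)\gtrsim\min(|z|^\gamma,1)\gtrsim|z|(1+\mathcal E)^{-2}.
\end{equation}
Note that $q$ and $\jump k$ are even in $\sigma$.

\begin{lemma}\label{lin}
Let $M=\mu e^P$, where $P$ is an invariant with $|P|$ small. If $k\in L^2(\jv^{-3}M\,dv)$ satisfies $\int Mkp=0$ for all invariants $p$, then
\[
\int\jv^{-3}Mk^2\lesssim J:=\iiint|z|(1+\mathcal E)^{-2}MM_*\jump k^2.
\]
\end{lemma}

\begin{proof}
For $0<a\le1$, let $J_a=\iiint|z|e^{-a\mathcal E}MM_*\jump k^2$. Apply \eqref{gap} to the Maxwellian $Me^{-a|v|^2}$. This gives invariants $p_a$ with
\[
\int\jv Me^{-a|v|^2}(k-p_a)^2\lesssim J_a.
\]
Since $J_1\le J_a$, restriction to $\mathbb B_1$ shows that $|p_a-p_1|^2\lesssim J_a$. So the displayed bound also holds with $p_1$ in place of $p_a$. Integrate it against $a\,da$ and use $\int_0^1ae^{-ay}da\approx(1+y)^{-2}$. We obtain $\int\jv^{-3}M(k-p_1)^2\lesssim J$. Finally, $\int Mp_1^2=-\int M(k-p_1)p_1\lesssim|p_1|\sqrt J$, whence $|p_1|^2\lesssim J$.
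\end{proof}

\begin{lemma}\label{key}
There is $\delta_0>0$ with the following property. If $Z:=\|f-\sqrt\mu\|_{L^2}^2\le\delta_0$, then there is an invariant $P$, depending continuously on $f$, such that $|P|^2\lesssim Z$ and $M=\mu e^P$ satisfies
\[
M\lesssim\mu^{9/10},\qquad\int\jv^{-3}(f-\sqrt M)^2\,dv\lesssim D.
\]
\end{lemma}

\begin{proof}
Consider the five equations $\int(f-\sqrt M)\sqrt M\,p=0$, where $p$ runs through a basis of invariants. At $(f,P)=(\sqrt\mu,0)$ their differential in $P$ is $-\frac12$ times a Gram matrix. The implicit function theorem gives a solution with $|P|^2\lesssim Z$. Then $k=f/\sqrt M-1$ satisfies the orthogonality condition of Lemma \ref{lin}, and $\int Mk^2\lesssim Z$. Because $M'M_*'=MM_*$,
\begin{equation}\label{qk}
q=\sqrt{MM_*}\big(\jump k+k'k_*'-kk_*\big).
\end{equation}
Lemma \ref{lin}, \eqref{low} and the bound $|z|(1+\mathcal E)^{-2}\lesssim\jv^{-3}$ give
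\[
\int\jv^{-3}Mk^2\lesssim D+\iint|z|(1+\mathcal E)^{-2}MM_*k^2k_*^2\lesssim D+Z\int\jv^{-3}Mk^2.
\]
The last term is absorbed if $\delta_0$ is small.
\end{proof}

Far from equilibrium we use the following quantitative form of an argument of Lions \cite{Li98}. Put $b_j=\min(b,j)$ and $\mathfrak b_j=\int b_j\,d\sigma$.

\begin{lemma}\label{vreg}
Let $\beta\in\mathscr R$, $0<\eta\le1$, and let $j\le n$ be a positive integer. Then $\beta(G)=\phi_1+\phi_2$, where $|\phi_1|\le\|\beta\|_\infty$ and
\[
\|\nabla_v\phi_1\|_{L^1(\mathbb B_L)}\le C_{L,\beta,j}\frac{|F|_1}\eta,\qquad
\|\phi_2\|_{L^1(\mathbb B_L)}\le C_{L,\beta}\Big(\eta+\frac1\eta\sqrt{D/\mathfrak b_j}\Big).
\]
\end{lemma}

\begin{proof}
The function $y\mapsto\beta(y^2)$ is Lipschitz. Let $m=\int\mu h\,dv$. If $m<\eta$, take $\phi_1=\beta(0)$. Otherwise take $\phi_1=\beta(h_j^2)$, where
\[
h_j=\frac1{m\mathfrak b_j\mu}\iint b_j(\mu h)'(\mu h)_*'\,dv_*d\sigma=h+\frac1{m\mathfrak b_j\sqrt\mu}\iint b_j\sqrt{\mu_*}\,q\,dv_*d\sigma.
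\]
The gain term in the first expression has integral $\mathfrak b_jm^2\le\mathfrak b_j|F|_1$. Together with \eqref{BD}, this gives $\|h_j\|_{W^{1,1}(\mathbb B_L)}\le C_{L,j}|F|_1/m$. For the second expression, note that $b_j\min(|z|^\gamma,1)\le K_n$ and that $\int\mu_*\min(|z|^\gamma,1)^{-1}dv_*$ is locally bounded. The Cauchy--Schwarz inequality gives $\|h_j-h\|^2_{L^2(\mathbb B_L)}\le C_LD/(m^2\mathfrak b_j)$.
\end{proof}

\subsection{The Linearized Operator}

Let
\[
\E(\phi,\psi)=\frac14\iiint K\mu\mu_*\jump\phi\jump\psi,
\]
and let $\mathscr V$ be the Hilbert space of functions with $\|\phi\|_{\mathscr V}^2=\int\jv^{-3}\mu\phi^2+\E(\phi,\phi)<\infty$.

\begin{lemma}\label{dense}
$C_c^\infty(\R^3)$ is dense in $\mathscr V$.
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is smooth and $|\phi|+|\nabla\phi|\le Ce^{a|v|^2}$ with $a<1/4$. Then $|\jump{\chi_R\phi}|\lesssim\vartheta|z|e^{a\mathcal E}$ uniformly in $R$. By dominated convergence, $\chi_R\phi\to\phi$ in $\mathscr V$.

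For general $\phi\in\mathscr V$ and $0<t\le1$, set
\[
\phi_t(v)=\int\phi(e^{-t}v+c_ty)\mu(y)\,dy,\qquad c_t^2=\tfrac12(1-e^{-2t}).
\]
By the Cauchy--Schwarz inequality, $\phi_t$ satisfies the preceding bound for every $a>e^{-2t}/(3+e^{-2t})$, hence for some $a<1/4$. Furthermore,
\[
\jump{\phi_t}(v,v_*,\sigma)=\int\jump\phi(e^{-t}v+c_ty,e^{-t}v_*+c_ty,\sigma)\mu(y)\,dy.
\]
In the variables $V=(v+v_*)/2$ and $z$, the weight $\mu\mu_*$ is a multiple of $e^{-|V|^2-|z|^2/4}$. The random map $V\mapsto e^{-t}V+c_ty$ preserves the Gaussian law of $V$, while $z$ is replaced by $e^{-t}z$. Jensen's inequality therefore gives $\E(\phi_t,\phi_t)\le e^{(3+\gamma)t}\E(\phi,\phi)$.

Since $\phi_t\to\phi$ in $L^1_{\rm loc}$, Lemma \ref{lin} shows that $\phi_t$ is bounded in $\mathscr V$. So $\phi_t\rightharpoonup\phi$ in $\mathscr V$, and $\phi$ lies in the closure of $C_c^\infty$.
\end{proof}

Let $\mathcal A=v\otimes v-\frac13|v|^2\mathbb I$ and $\mathcal B=\frac12(|v|^2-5)v$. By Lemma \ref{lin} and the Lax--Milgram theorem, there are unique $\widehat{\mathcal A},\widehat{\mathcal B}\in\mathscr V$, orthogonal to the invariants, such that
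\[
\E(\widehat{\mathcal A},\phi)=\langle\mathcal A,\phi\rangle,\qquad\E(\widehat{\mathcal B},\phi)=\langle\mathcal B,\phi\rangle\qquad\text{for all }\phi\in\mathscr V.
\]
Invariance under $O(3)$ gives $\langle\widehat{\mathcal A},\mathcal B\rangle=\langle\mathcal A,\widehat{\mathcal B}\rangle=0$ and defines $\nu,\kappa>0$ through
\begin{equation}\label{coeff}
\langle\widehat{\mathcal A}_{ij},\mathcal A_{kl}\rangle=\nu\Big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac23\delta_{ij}\delta_{kl}\Big),\qquad
\langle\widehat{\mathcal B}_i,\mathcal B_j\rangle=\frac52\kappa\,\delta_{ij}.
\end{equation}

\section{A Priori Estimates}\label{S3}

In this section $\eps$ is small and $\mathcal H^\eps(0)\le C$. The triple $(F,E,B)$ is either a renormalized solution, in which case $n=\infty$ and $\lambda=1$, or a solution of the $n$-th regularized system with $n\ge\eps^{-3}$. We now write $D=\lambda D_n(F)$. Since $\lambda\le1$, the bounds of Lemma \ref{upper} hold for $\lambda Q_n$ with this $D$.

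Fix an arbitrary $T>0$. Double integrals without further indication are over $(0,T)\times\T^3$, and constants may depend on $T$. The letter $\zeta$ denotes a smooth nonincreasing function of $t$, supported in $[0,T)$, with $\zeta(0)=1$. We set
\[
R=|\log\eps|,\qquad\mathsf H=\int\mu\,\mathfrak h(G)\,dv,\qquad g^\eps=\eps^{-1}\beta_1(G).
\]

\subsection{Consequences of the Entropy Inequality}

By \eqref{entropy},
\begin{equation}\label{basic}
\sup_t\int\mathsf H\,dx\lesssim\eps^2,\qquad\iint D\lesssim\eps^4,\qquad\sup_t\|(E,B)\|_{L^2}\lesssim1.
\end{equation}
We have $(h-1)^2+\beta_1(G)^2+G\one_{G>3/2}\lesssim\mathfrak h(G)$. Young's inequality $Gy\le\mathfrak h(G)+e^y$ gives, for every $\eta>0$,
\begin{equation}\label{young}
\int\jv^2F\lesssim1+\mathsf H,\qquad\int_{|v|>R}\jv^2F\lesssim\mathsf H+\eps^{10},\qquad\int\jv^\varkappa F\le\eta\mathsf H+C_\eta.
\end{equation}
Hence $g^\eps$ is bounded in $L^\infty_tL^2(\mu\,dvdx)$. Moreover, for almost every $t$ and for $t=0$,
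\begin{equation}\label{trunc}
\int_{\T^3}\!\int_{\R^3}\jv^2\Big|\frac{F-\mu}\eps-\chi_R\mu g^\eps\Big|\,dvdx\lesssim\eps R^2.
\end{equation}

Let $\G$ be the set of $(t,x)\in(0,T)\times\T^3$ where $\|f-\sqrt\mu\|^2_{L^2_v}\le\delta_0$. On $\G$ we have $\lambda\gtrsim1$, and we define $P$ and $M$ by Lemma \ref{key}. On $\G^c$ we put $P=0$ and $M=\mu$. Then
\begin{equation}\label{good}
|\G^c|\lesssim\eps^2,\qquad|P|^2\lesssim\min(\mathsf H,1),\qquad\one_\G\int\jv^{-3}(f-\sqrt M)^2\lesssim D.
\end{equation}

\begin{lemma}\label{XY}
We have $\iint(X+Y)\lesssim\eps^2$. If $|\G^c|+\iint|P|^3=o(\eps^2)$, then $\iint X=o(\eps^2)$. Moreover, on $\G$,
\begin{equation}\label{large}
\int_{|v|\le2R}\jv^3F\one_{G>3/2}\,dv\lesssim|P|^3+R^6D.
\end{equation}
\end{lemma}

\begin{proof}
Work on $\G$, and split $\{G>3/2\}$ into the part $A_1$ where $M\le\frac56F$ and its complement $A_2$. On $A_1$ we have $\mu\le F\lesssim(f-\sqrt M)^2$. On $A_2$ we have $F\le\frac65M$ and $P(v)\ge\log\frac54$, so $1\lesssim|P|^3\jv^6$. This proves \eqref{large}. By H\"older's inequality,
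\[
\int_{A_1}\mu^{4/5}\lesssim\Big(\int_{A_1}\jv^{-3}\mu\Big)^{3/4}\lesssim D^{3/4}.
\]
Together with \eqref{young}, this gives on $\G$
\[
X\lesssim|P|^3+R^6D+D^{3/4}+R^{\varkappa-2}\mathsf H+\eps^{10},\qquad Y\lesssim|P|^2+R^5D+\mathsf H+\eps^{10}.
\]
On $\G^c$ we use $Y\lesssim1+\mathsf H$ and $X\le\eta\mathsf H+C_\eta$. The assertions now follow from \eqref{basic}, \eqref{good} and $\varkappa<2$.
\end{proof}

\subsection{Conservation Defects}

Define
\[
(\rho^\eps,u^\eps,\theta^\eps)=\Big\langle\Big(1,v,\frac{|v|^2}3-1\Big)\chi_R,g^\eps\Big\rangle,\qquad
\delta_\eps=\eps R^2+\frac1\eps\Big(\iint X\Big)^{1/2}.
\]
These moments are bounded in $L^\infty_tL^2_x$, and $\delta_\eps\lesssim1$ by Lemma \ref{XY}.

\begin{lemma}\label{defect}
For every invariant $p$, the identity
\begin{equation}\label{mom}
\partial_t\langle p\chi_R,g^\eps\rangle+\frac1\eps\nabla_x\cdot\langle vp\chi_R,g^\eps\rangle
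=\langle\chi_R\mathsf F\cdot\nabla_vp,g^\eps\rangle+\frac1\tau E\cdot\langle v,p\rangle+\frac1\eps\int p\chi_R\,m_{\beta_1}(dv)+\mathsf r_p
\end{equation}
holds weakly, with its initial datum, and $\iint|\mathsf r_p|\lesssim|p|\delta_\eps$. Moreover,
\begin{equation}\label{mb}
\frac1\eps\int\zeta\jv^2\chi_R\,dm_{\beta_1}\le C\delta_\eps-2\alpha\iint\zeta E\cdot u^\eps.
\end{equation}
Finally, $|m_\beta|([0,T]\times\T^3\times\mathbb B_L)\le C_{\beta,L}\,\eps$ for all $\beta\in\mathscr R$ and all $L$.
\end{lemma}

\begin{proof}
Test \eqref{req} for $\beta_1$ with $\eps^{-1}p\chi_R$. By Lemma \ref{upper}(2), the collision term has $L^1$ norm at most $C|p|\eps^{-3}\iint(R^2D+\sqrt{DX})\lesssim|p|\delta_\eps$. The functions $\nabla\chi_R$ and $\chi_R(G\dot\beta_1-\beta_1)-1$ are bounded and vanish where $\mathbf e=0$. Also $(v\times B)\cdot\nabla\chi_R=0$ and $|g^\eps|\lesssim\eps^{-1}$. The remaining errors are therefore at most
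\[
C|p|\,\eps^{-1}|E|\int\jv^3\mu\,\mathbf e\,dv\lesssim|p|\,\eps^{-1}|E|\sqrt X.
\]
This proves \eqref{mom}.

Now take $p=\jv^2$ and test \eqref{mom} with $\zeta$. By \eqref{trunc}, conservation of mass and \eqref{energy},
\[
\int\big(\langle p\chi_R,g^\eps(t)\rangle-\langle p\chi_R,g^\eps(0)\rangle\big)dx\le C\eps R^2.
\]
Since $-\dot\zeta\ge0$, we get \eqref{mb}. Its right side is bounded, and $T$ and $\zeta$ are arbitrary. So the last assertion holds for $\beta_1$.

It remains to treat a concave $\beta$ with $\beta(1)=0$. Put $\tilde\beta=\beta-\dot\beta(1)\beta_1$. Then
\begin{equation}\label{quad}
|\tilde\beta(G)|\lesssim\min(|h-1|^2,1),\qquad|G\dot{\tilde\beta}(G)|\lesssim\min(|h-1|,1).
\end{equation}
Test \eqref{req} for $\tilde\beta$ with $\zeta\chi_L$. The time derivative and the initial datum contribute $O(\eps^2)$, and the force terms contribute $O(\eps)$. By Lemma \ref{upper}(1), the collision term is at most $C\eps^{-2}\iint(D+\sqrt{DY})\lesssim\eps$. Hence $\int\zeta\chi_L\,dm_{\tilde\beta}=O(\eps)$. As $m_\beta=m_{\tilde\beta}+\dot\beta(1)m_{\beta_1}$ is nonnegative, the proof is complete.
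\end{proof}

\subsection{Gain of Integrability}

Choose $\beta_2\in\mathscr R$ with $\beta_2(G)\approx\min(|h-1|^2,1)$. It satisfies \eqref{quad}. Let $\mathsf P_N$, $N=1,2,4,\dots$, be the Littlewood--Paley projections in $x$.

\begin{lemma}\label{besov}
Let $j\in\{1,2\}$, $\psi\in C_c^\infty(\R^3)$ and $\varrho=\eps^{-j}\langle\psi,\beta_j(G)\rangle$. Then
\[
\|\mathsf P_N\varrho\|_{L^1((0,T)\times\T^3)}\le C_\psi N^{-1/15}.
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{avg} to $\phi=\eps^{-j}\zeta\psi\mu\beta_j(G)$, extended by zero to $t<0$. This function has $L^1$ norm $O(1)$ and $L^2$ norm $O(\eps^{-1})$.

To check hypothesis \eqref{hyp}, multiply \eqref{req} by $\eps^{1-j}\zeta\psi$. By \eqref{basic} and \eqref{quad}, the functions $\eps^{1-j}\mathsf F\beta_j(G)$ and $\eps^{1-j}E(G\dot\beta_j-\beta_j)$ are bounded in $L^1$ on the support of $\zeta\psi$. So are the terms coming from $\dot\zeta$ and from the initial datum. The measure $\eps^{1-j}m_{\beta_j}$ is bounded by Lemma \ref{defect}. By Lemma \ref{upper}(1), the collision term contributes at most
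\[
C\eps^{-1-j}\iint\Big(D+\sqrt{D\big(Y+\dot\beta_j(1)^2\big)}\Big)\lesssim1,
\]
since $\dot\beta_2(1)=0$. Thus \eqref{hyp} holds with $C_0\lesssim1$.

Next we decompose $\phi=\phi_1+\phi_2$, given $0<\eta\le1$.
\begin{itemize}
\item On $\G$, define $\phi_1$ by replacing $G$ with $e^P$. On the support of $\psi$, the function $\beta_j(e^P)$ and its gradient are $O(|P|^j)$. By \eqref{good}, the $L^1_v$ norm of $\beta_j(G)-\beta_j(e^P)$ there is $O(\sqrt D\,\mathsf H^{(j-1)/2})$.
\item On $\G^c\cap\{|F|_1\le n\}$ we have $\lambda\ge1/2$, and we use Lemma \ref{vreg} with the kernel $b_1$. Here $\iint_{\G^c}(1+|F|_1)\lesssim\eps^2$ and $\iint_{\G^c}\sqrt D\lesssim\eps^3$.
\item The set $\{|F|_1>n\}$ has measure at most $T\eps^3$. There we take $\phi_1=0$.
\end{itemize}
Altogether, $\|\nabla_v\phi_1\|_{L^1}\lesssim\eta^{-1}$ and $\|\phi_2\|_{L^1}\lesssim\eta+\eps/\eta$. With $\eta=\max(N^{-1/5},\eps^{1/2})$, the two bounds of Lemma \ref{avg} give
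\[
\|\mathsf P_N(\zeta\varrho)\|_{L^1}\lesssim\min\big(N^{-1/5}+\eps^{1/2},\ \eps^{-1}N^{-1/5}\big)\lesssim N^{-1/15}.
\]
In the last step, use the first bound if $N\le\eps^{-15/2}$ and the second otherwise. Since $T$ and $\zeta$ are arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{compact}
Let $\Phi_L=\int_{\mathbb B_L}\mu\min(|h-1|^2,1)\,dv$. Then $\eps^{-2}\Phi_L$ is bounded in $L^{51/50}((0,T)\times\T^3)$ for every $L$. As $\eps\to0$,
\begin{equation}\label{small}
|\G^c|+\iint|P|^3=o(\eps^2),\qquad\delta_\eps\to0.
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho=\eps^{-2}\langle\chi_L,\beta_2(G)\rangle$, so that $\eps^{-2}\Phi_L\lesssim\varrho$. Bernstein's inequality and Lemma \ref{besov} give $\|\mathsf P_N\varrho\|_{L^1_tL_x^{50/49}}\lesssim N^{3/50-1/15}$, which is summable. Also $\varrho$ is bounded in $L^\infty_tL^1_x$. The first claim follows from
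\[
\int\varrho^{51/50}dx\le\|\varrho\|_{L^1_x}^{1/50}\|\varrho\|_{L_x^{50/49}}.
\]

Fix $A\ge1$. The set $\{\mathsf H>A\}$ has measure at most $C\eps^2/A$. Where $\mathsf H\le A$, the region $\{|v|>L\}\cup\{G>L\}$ contributes at most $\delta_0/2$ to $\int(f-\sqrt\mu)^2$, provided $L=L(A)$ is large. This follows from \eqref{young} and the superlinear growth of $\mathfrak h$. Consequently $\Phi_L\ge\delta_0/(2L)$ on $\G^c\cap\{\mathsf H\le A\}$. By the first claim, this set has measure at most $C_A\eps^{51/25}$. Letting $\eps\to0$ and then $A\to\infty$, we get $|\G^c|=o(\eps^2)$.

On $\G$, comparison of $h$ with $e^{P/2}$ in $L^2(\mathbb B_1)$ gives $|P|^2\lesssim\Phi_1+D$. Since $|P|\lesssim1$, it follows that $|P|^3\lesssim\Phi_1^{51/50}+D$. Thus $\iint|P|^3=o(\eps^2)$, and Lemma \ref{XY} gives $\delta_\eps\to0$.
\end{proof}

\section{Global Existence}\label{S4}

In this section $\eps$ is fixed and constants may depend on it.

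\subsection{The Regularized System}

\begin{lemma}\label{approx}
For admissible data and $n<\infty$, the $n$-th regularized system has a global solution.
\end{lemma}

\begin{proof}
This is the usual construction. First let $(E,B)$ be given, continuous on $[0,T]$ with values in the range of $\Pi_n$. The characteristics form a measure-preserving flow, along which $|v|$ changes at a bounded rate. Since $K_n$ is bounded, the map $F\mapsto\lambda Q_n(F)$ is Lipschitz on the positive cone of $L^1_{x,v}$. Its loss part is $F$ times a bounded function, and it grows at most linearly in $L^1(\jv^2)$. Picard iteration along the characteristics gives a unique $F\ge0$ in $C([0,T];L^1)$ with bounded second moment. It depends continuously on $F_0$ and on the fields.

The chain rule along the characteristics gives \eqref{req} with $m_\beta=0$. We also obtain the continuity equation and $\frac d{dt}\iint|v|^2F=2\alpha\iint E\cdot vF$. If $ce^{-C|v|^2}\le F_0\le C$, bounds of the same form persist on $[0,T]$. For the upper bound, use that $v_*\mapsto v_*'$ is nondegenerate when $\vartheta\le\pi/2$. Multiplication by $\log F$ then gives
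\[
\iint F\log F(t)+\eps^{-2}\int_0^t\!\!\int\lambda D_n\le\iint F_0\log F_0.
\]
Approximation of $F_0$ and lower semicontinuity extend this to all admissible $F_0$.

The projected Maxwell system is a linear system of ordinary differential equations. Solving it with the current of $F$ defines a continuous and compact map on the fields. For small $T$ it preserves a ball, and Schauder's theorem gives a fixed point. At a fixed point the total energy is conserved, so the construction can be iterated to all times. Adding the conservation of mass and energy to the last inequality yields \eqref{entropy}. The continuity equation propagates Gauss's law.
\end{proof}

\subsection{Proof of Global Existence}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $(F_n,E_n,B_n)$ be solutions of the regularized systems. By \eqref{entropy} and the Dunford--Pettis theorem, a subsequence converges to a limit solution $(F,E,B)$. Now let $(F,E,B)$ be any limit solution and assume $\int b\,d\sigma=\infty$, so that $\mathfrak b_j\to\infty$.

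We first show that $F_n\to F$ strongly. Let $\beta\in\mathscr R$ and $\psi\in C_c^\infty(\R^3)$. By \eqref{req} and Lemma \ref{upper}(1), the functions $\zeta\psi\mu\beta(G_n)$ satisfy \eqref{hyp} uniformly in $n$. By \eqref{avgb}, the high spatial frequencies of $\langle\psi,\beta(G_n)\rangle$ are uniformly small in $L^1$. By \eqref{req}, each Fourier coefficient has bounded variation in $t$, uniformly in $n$. So these averages are compact in $L^1((0,T)\times\T^3)$.

Apply Lemma \ref{vreg} outside the set $\{|F_n|_1>n\}$, whose measure is at most $T/n$. Choosing first $\eta$ small and then $j$ large, we see that $\beta(G_n)$ is equicontinuous in $L^1_{\rm loc}$ under translations in $v$. Hence $\beta(G_n)$ is compact in $L^1_{\rm loc}$. The entropy bound removes the truncation. Along a subsequence, $F_n\to F$ almost everywhere and in $L^1(\jv^a\,dtdxdv)$ on bounded time intervals, for each $a<2$.

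Maxwell's equations pass to the limit, and so do \eqref{energy} and \eqref{entropy}, by lower semicontinuity. The transport and force terms of \eqref{req} converge, because bounded continuous functions of $G_n$ converge strongly in $L^2_{\rm loc}$.

For the collision term, let $\beta$ be concave and $\varphi\ge0$. The decomposition of \cite{AV} reads, for any density $F$ and finite $n$,
\begin{align*}
\int\varphi\dot\beta(G)Q_n(F)\,dv={}&\iiint K_n\mu\beta(G)F_*(\varphi'-\varphi)
+\iiint K_n\varphi\big(G\dot\beta(G)-\beta(G)\big)(\mu'F_*'-\mu F_*)\\
&+\iiint K_n\varphi\mu'F_*'\big(\beta(G)+\dot\beta(G)(G'-G)-\beta(G')\big).
\end{align*}
By Lemma \ref{cancel}, each of the first two terms has the form $\iint\omega(G)S_n(v,v_*)F_*\,dvdv_*$. Here $\omega$ is bounded and continuous, $S_n$ converges pointwise, and $|S_n|\lesssim\mu(v)\Psi(v-v_*)$. By \eqref{ang} and the strong convergence, these terms converge in $L^1_{t,x}$ along $F_n$, also after multiplication by $\lambda$. The third integrand is nonnegative, so Fatou's lemma applies. For the fixed density $F$, the same formula, with dominated and monotone convergence, identifies the sum of the three limiting integrals with \eqref{defQ}. Therefore \eqref{req} holds with a remainder that is nonnegative on nonnegative test functions. This remainder is the measure $m_\beta$.
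\end{proof}

\section{Limit to the Incompressible NSFM System}\label{S5}

\begin{proof}[Proof of Theorem \ref{th2}]
In Steps 1--5 we consider a family as in Section \ref{S3}; limit solutions are treated in Step 6. We pass to subsequences without comment. Let $\alpha_0=\lim\alpha\in\{0,1\}$. By \eqref{basic}, the functions $g^\eps$, $E^\eps$, $B^\eps$ and their initial values have weak limits. By \eqref{trunc}, the limit $g$ of $g^\eps$ satisfies $\eps^{-1}(F^\eps-\mu)\rightharpoonup\mu g$ in the stated sense.

\smallskip\noindent\textbf{Step 1. Compactness in space.}
The function $y\mapsto\beta_1(y^2)$ is Lipschitz, and $|\beta_1(e^y)-y|\lesssim y^2$. So \eqref{good} and \eqref{small} give
\begin{equation}\label{gP}
\iint\int_{|v|\le2R}\mu\Big|g^\eps-\frac P\eps\Big|^2\lesssim\frac1{\eps^2}\Big(|\G^c|+\iint\big(|P|^4+R^3D\big)\Big)\to0.
\end{equation}
Thus $g=\rho+u\cdot v+\theta\frac{|v|^2-3}2$, where $(\rho,u,\theta)$ is the weak limit of $(\rho^\eps,u^\eps,\theta^\eps)$. The corresponding coefficients of $P/\eps$ differ from $(\rho^\eps,u^\eps,\theta^\eps)$ by $o(1)$ in $L^2_{t,x}$.

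Choose five functions $\psi\in C_c^\infty(\mathbb B_1)$ dual to the basis $1,v_i,\frac{|v|^2-3}2$. By \eqref{gP}, the averages $\langle\psi,g^\eps\rangle$ also differ from $(\rho^\eps,u^\eps,\theta^\eps)$ by $o(1)$ in $L^2_{t,x}$. Their squares are at most $C\eps^{-2}\Phi_1$, so they are bounded in $L^{51/25}$. Interpolation with Lemma \ref{besov} yields
\begin{equation}\label{xcomp}
\lim_{N\to\infty}\limsup_{\eps\to0}\|(1-\Pi_N)(\rho^\eps,u^\eps,\theta^\eps)\|_{L^2((0,T)\times\T^3)}=0.
\end{equation}

\smallskip\noindent\textbf{Step 2. Local conservation laws.}
By \eqref{trunc}, the current $\eps^{-1}\int vF^\eps dv$ equals $u^\eps+o(1)$ in $L^\infty_tL^1_x$. The energy identity for the first $N$ modes of Maxwell's equations, together with $\alpha\tau=\eps$, gives
\[
\alpha\iint\zeta\,\Pi_NE^\eps\cdot u^\eps=-\frac\eps2\int\zeta\,\frac d{dt}\|\Pi_N(E^\eps,B^\eps)\|_{L^2}^2\,dt+o(1)\to0.
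\]
By \eqref{xcomp}, the same limit holds without $\Pi_N$. So the right side of \eqref{mb} tends to zero. Put
\[
\pi^\eps=\rho^\eps+\theta^\eps,\qquad\mathcal A^\eps=\eps^{-1}\langle\mathcal A\chi_R,g^\eps\rangle,\qquad\mathcal B^\eps=\eps^{-1}\langle\mathcal B\chi_R,g^\eps\rangle.
\]
Then \eqref{mom} becomes
\begin{equation}\label{cons}
\left\{\begin{aligned}
&\partial_t\rho^\eps+\frac1\eps\nabla_x\cdot u^\eps=o(1),\\
&\partial_tu^\eps+\frac1\eps(\nabla_x\pi^\eps-\alpha E^\eps)+\nabla_x\cdot\mathcal A^\eps=\alpha\rho^\eps E^\eps+u^\eps\times B^\eps+o(1),\\
&\partial_t\theta^\eps+\frac2{3\eps}\nabla_x\cdot u^\eps+\frac23\nabla_x\cdot\mathcal B^\eps=\frac23\alpha E^\eps\cdot u^\eps+o(1).
\end{aligned}\right.
\end{equation}
The equations hold with their initial data. Each $o(1)$ is a measure on $[0,T]\times\T^3$ whose total variation tends to zero.

\smallskip\noindent\textbf{Step 3. The fluxes.}
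Let $r^\eps=2\eps^{-2}(f/\sqrt M-1)\one_\G$. By \eqref{good}, $\sqrt Mr^\eps$ is bounded in $L^2(\jv^{-3}dtdxdv)$. Denote its weak limit by $\sqrt\mu\,r$.

Let $\Xi\in\{\mathcal A,\mathcal B\}$. The set $\G^c$ contributes at most $C\eps^{-2}|\G^c|$ to the $L^1$ norm of $\Xi^\eps$. On $\G$, estimate \eqref{large} allows us to replace $\eps\mu g^\eps$ by
\[
F-\mu=\mu\Big(P+\frac12P^2\Big)+O\big(|P|^3\mu^{1/2}\big)+\eps^2Mr^\eps+(f-\sqrt M)^2.
\]
The last term contributes $O(\eps^{-2}R^6D)$, and $\Xi$ is orthogonal to $P$. By \eqref{small},
\[
\Xi^\eps=\frac12\big\langle\Xi,(P/\eps)^2\big\rangle+\int\Xi\chi_RMr^\eps\,dv+o(1)\quad\text{in }L^1_{t,x}.
\]
Since $P\to0$ in measure and $M\lesssim\mu^{9/10}$, the middle term converges weakly to $\langle\Xi,r\rangle$. Computing Gaussian moments and using \eqref{gP}, we conclude that, weakly in $L^1$,
\begin{equation}\label{flux}
\mathcal A^\eps-u^\eps\otimes u^\eps+\frac13|u^\eps|^2\mathbb I\rightharpoonup\langle\mathcal A,r\rangle,\qquad
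\mathcal B^\eps-\frac52u^\eps\theta^\eps\rightharpoonup\langle\mathcal B,r\rangle.
\end{equation}

We now identify $r$. The function $\eps^{-2}\sqrt{\lambda K_n}\,q$ is bounded in $L^2$, so its restriction to $\G^c$ tends weakly to zero. On $\G$, apply \eqref{qk} with $k=\eps^2r^\eps/2$. After division by $\eps^2$, the quadratic terms are $O(\eps^2)$ in $L^1_{\rm loc}$. Hence
\begin{equation}\label{qlim}
\eps^{-2}\sqrt{\lambda K_n}\,q\rightharpoonup\frac12\sqrt{K\mu\mu_*}\,\jump r\quad\text{weakly in }L^2.
\end{equation}
In particular $r\in L^2((0,T)\times\T^3;\mathscr V)$.

Test \eqref{req} for $\beta_1$ with a fixed $\varphi\in C_c^\infty(\R^3)$, and use \eqref{T12}. The measure $m_{\beta_1}$ and the term $\eps^{-2}\lambda\mathcal T_2$ are $O(\eps)$. So is the contribution of $q^2$ to $\eps^{-2}\lambda\mathcal T_1$ in \eqref{qq}. Since $\iint Y\to0$, \eqref{ang} shows that
\[
\sqrt{\lambda K_n}\,\dot\beta_1(G)\tilde\varphi\sqrt{FF_*}\to\sqrt K\,\tilde\varphi\sqrt{\mu\mu_*}\quad\text{strongly in }L^2.
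\]
By \eqref{qlim} and the symmetries, $\eps^{-2}\lambda\mathcal T_1$ tends weakly to $\iiint K\mu\mu_*\tilde\varphi\jump r=-\E(r,\varphi)$. Therefore
\begin{equation}\label{kin}
\nabla_x\cdot\langle v\varphi,g\rangle-\alpha_0E\cdot\langle v,\varphi\rangle=-\E(r,\varphi).
\end{equation}
By Lemma \ref{dense}, this holds for all $\varphi\in\mathscr V$. With $\pi=\rho+\theta$, we have
\[
v\cdot\nabla_xg=\mathcal A:\nabla_xu+\mathcal B\cdot\nabla_x\theta+v\cdot\nabla_x\pi+\tfrac13|v|^2\nabla_x\cdot u.
\]
Taking $\varphi=1,v,\widehat{\mathcal A},\widehat{\mathcal B}$ in \eqref{kin} gives
\begin{equation}\label{const}
\begin{gathered}
\nabla_x\cdot u=0,\qquad\nabla_x\pi=\alpha_0E,\\
\langle\mathcal A,r\rangle=-\nu\big(\nabla_xu+(\nabla_xu)^{\mathsf T}\big),\qquad\langle\mathcal B,r\rangle=-\tfrac52\kappa\nabla_x\theta.
\end{gathered}
\end{equation}
So $\nabla_xu,\nabla_x\theta\in L^2$. By \eqref{kin}, $r+\widehat{\mathcal A}:\nabla_xu+\widehat{\mathcal B}\cdot\nabla_x\theta$ is $\E$-orthogonal to $\mathscr V$. Consequently,
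\begin{equation}\label{diss}
\int\E(r,r)\,dx=\int\Big(\nu|\nabla_xu|^2+\frac52\kappa|\nabla_x\theta|^2\Big)dx.
\end{equation}

\smallskip\noindent\textbf{Step 4. The nonlinear terms.}
For $U=(\rho,u,\theta,E,B)$, put
\[
\mathcal N(U)=\nabla_x\cdot(u\otimes u)-\alpha\rho E-u\times B,\qquad\mathcal M(U)=\nabla_x\cdot(u\theta)-\tfrac25\alpha E\cdot u,
\]
with $\alpha_0$ in place of $\alpha$ for the limit. We claim that
\begin{equation}\label{claim}
\mathcal P\mathcal N(U^\eps)\to\mathcal P\mathcal N(U),\qquad\mathcal M(U^\eps)\to\nabla_x\cdot(u\Theta)
\end{equation}
in the sense of distributions. It suffices to test with functions that are trigonometric polynomials in $x$. Each product contains one of $\rho^\eps,u^\eps,\theta^\eps$, and its other factor is bounded in $L^2$. By \eqref{xcomp}, we may therefore replace $U^\eps$ by $\Pi_NU^\eps$ with $N$ fixed, and let $N\to\infty$ at the end. For the rest of this step, all unknowns denote these projections.

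Put $\Theta^\eps=\frac35\theta^\eps-\frac25\rho^\eps$ and $\varpi^\eps=\nabla_x\times u^\eps+B^\eps$. By \eqref{cons} and Faraday's law, the singular terms cancel in the equations for $\Theta^\eps$ and $\varpi^\eps$. By \eqref{flux}, these two functions have bounded variation in time, uniformly in $\eps$. So they converge strongly in $L^2_{t,x}$, together with all their spatial derivatives. Also, by \eqref{cons},
\begin{gather*}
\eps\partial_t\rho^\eps=-\nabla_x\cdot u^\eps+O(\eps),\qquad\eps\partial_t\pi^\eps=-\tfrac53\nabla_x\cdot u^\eps+O(\eps),\\
\eps\partial_tu^\eps=\alpha E^\eps-\nabla_x\pi^\eps+O(\eps),
\end{gather*}
where $O(\eps)$ refers to total variation. We use the Leibniz rule for bounded functions of bounded variation and the relations $\pi^\eps=\frac53(\Theta^\eps+\rho^\eps)$ and $\theta^\eps=\Theta^\eps+\frac25\pi^\eps$. This gives
\begin{align*}
\mathcal N(U^\eps)&=-u^\eps\times\varpi^\eps-\tfrac53\rho^\eps\nabla_x\Theta^\eps+\nabla_x\big(\tfrac12|u^\eps|^2-\tfrac56|\rho^\eps|^2\big)-\eps\partial_t(\rho^\eps u^\eps)+O(\eps),\\
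\mathcal M(U^\eps)&=\nabla_x\cdot(u^\eps\Theta^\eps)-\tfrac\eps5\partial_t\big(|u^\eps|^2+\tfrac35|\pi^\eps|^2\big)+O(\eps).
\end{align*}
Apart from the gradient and the terms carrying a factor $\eps$, every product on the right has a strongly convergent factor. By \eqref{const}, the limit satisfies the first identity without the terms in $\eps$. This proves \eqref{claim}. The products are bounded in $L^\infty_tL^1_x$, so \eqref{claim} also holds for test functions that do not vanish at $t=0$.

\smallskip\noindent\textbf{Step 5. The limit equations and the energy inequality.}
Combine the first and third equations of \eqref{cons}. Using \eqref{flux}, \eqref{const} and \eqref{claim}, we obtain the equation for $\Theta$ with its initial datum. Gauss's laws give $\nabla_x\cdot E=\alpha_0\rho$ and $\nabla_x\cdot B=0$.

If $\tau=1$, test the second equation of \eqref{cons} with divergence-free fields, and pass to the limit in Maxwell's equations. This gives \eqref{NSFM}. If $\tau=\eps$, add Faraday's law, divided by $\eps$, to the curl of that equation. In the limit we get the first equation of \eqref{QS}. Amp\`ere's law gives $\nabla_x\times B=u$, and \eqref{const} gives $E=\nabla_x\pi$. In both cases the initial conditions come from the weak formulations.

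For a bounded function $\psi$, Young's inequality gives
\[
\eps^{-2}\mathfrak h(G)\ge\psi\frac{G-1}\eps-\frac{e^{\eps\psi}-1-\eps\psi}{\eps^2}.
\]
Letting $\eps\to0$ and optimizing in $\psi$, we find for every bounded $a(t)\ge0$ that
\[
\liminf_{\eps\to0}\eps^{-2}\iint a\,\mathsf H\ge\frac12\iint a\,\langle g,g\rangle=\frac12\iint a\Big(\rho^2+|u|^2+\frac32\theta^2\Big).
\]
Multiply \eqref{entropy} by $a(t)$ and integrate. Weak lower semicontinuity, \eqref{qlim} and \eqref{diss} then give \eqref{Leray}. A diagonal extraction in $T$ makes all statements global in time.

\smallskip\noindent\textbf{Step 6. Limit solutions.}
Fix countable dense families of continuous compactly supported test functions for the density and for the fields. If $(F^\eps,E^\eps,B^\eps)$ is a limit solution, choose a regularized solution with index $n\ge\eps^{-3}$ such that
\[
\eps^{-1}(F^\eps_n-F^\eps),\qquad E_n^\eps-E^\eps,\qquad B_n^\eps-B^\eps
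\]
have integrals of size at most $\eps$ against the first $\lfloor1/\eps\rfloor$ test functions. Steps 1--5 apply to these regularized solutions. By convexity, the limit solutions inherit the first and third bounds in \eqref{basic}. By \eqref{trunc}, their fluctuations are therefore relatively compact in the stated weak topologies. By the choice of $n$, they have the same limits. This completes the proof.
\end{proof}

\appendix
\section{An Averaging Lemma}\label{App}

The following lemma is an elementary quantitative version of the hypoelliptic transfer in \cite{ASR11}.

\begin{lemma}\label{avg}
Let $0<\eps\le1$, and let $\phi\in L^2(\R\times\T^3\times\R^3)$ be supported in $[0,T]\times\T^3\times\mathbb B_L$. Suppose that for all smooth $\psi$,
\begin{equation}\label{hyp}
\Big|\int\phi\,(\eps\partial_t+v\cdot\nabla_x)\psi\Big|\le C_0\big(\|\psi\|_\infty+\|\nabla_v\psi\|_\infty\big).
\end{equation}
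Let $\varrho=\int\phi\,dv$, and let $\phi=\phi_1+\phi_2$ with $\phi_1$ supported in the same set. Then, with constants depending only on $T$ and $L$,
\begin{align}
\|\mathsf P_N\varrho\|_{L^1}&\lesssim C_0N^{-1/5}+N^{-2/5}\|\nabla_v\phi_1\|_{L^1}+\|\phi_2\|_{L^1},\label{avga}\\
\|\mathsf P_N\varrho\|_{L^1}&\lesssim(C_0+\|\phi\|_{L^2})N^{-1/5}.\label{avgb}
\end{align}
\end{lemma}

\begin{proof}
By duality, it suffices to bound $\int\phi\psi$ for $\psi=\mathsf P_N\tilde\psi$, where $\tilde\psi(t,x)$ is smooth, bounded by $1$, and supported in $-1\le t\le T+1$. Then $\|\psi\|_\infty+\|\psi\|_{L^2}\lesssim1$ and $\|\nabla_x\psi\|_\infty\lesssim N$. Also $\psi=\nabla_x\cdot V$ with $\|V\|_\infty\lesssim N^{-1}$.

Put $\psi_l=\psi(t+\eps l,x+lv)$ and $l_0=N^{-3/5}$. Since $\partial_l\psi_l=(\eps\partial_t+v\cdot\nabla_x)\psi_l$ and $|\nabla_v\psi_l|\lesssim lN$, hypothesis \eqref{hyp} gives
\[
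\Big|\int\phi(\psi-\psi_l)\Big|\lesssim C_0(l+l^2N)\lesssim C_0N^{-1/5},\qquad0\le l\le l_0.
\]
Now $\psi_{l_0}=l_0^{-1}\nabla_v\cdot[V(t+\eps l_0,x+l_0v)]$. Integration by parts in the term containing $\phi_1$ proves \eqref{avga}.

For \eqref{avgb}, average over $l\in(0,l_0)$. Let $(\xi,k)$ be the Fourier variables dual to $(t,x)$. The average of $\psi_l$ is obtained from $\psi$ by a multiplier bounded by $\min(1,2/(l_0|\eps\xi+k\cdot v|))$. For $|k|\approx N$, the square of this multiplier has integral $O((l_0N)^{-1})$ over $\mathbb B_L$. By Plancherel's theorem, the average of $\psi_l$ has norm $O(N^{-1/5})$ in $L^2(\R\times\T^3\times\mathbb B_L)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\end{document}
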